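\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\d{\partial}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\les{\lesssim}
\def\X{\mathcal{X}}
\def\mA{\mathcal{A}}
\def\mL{\mathcal{L}}
\def\mM{\mathcal{M}}
\def\mP{\mathcal{P}}
\def\mR{\mathcal{R}}
\def\mT{\mathcal{T}}
\def\sV{\mathsf{V}}
\def\sB{\mathsf{B}}
\def\sa{\mathsf{a}}
\def\sg{\mathsf{g}}
\def\bu{\mathbf{u}}
\def\bv{\mathbf{v}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}

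\begin{document}

\title[Rough cylindrical jets]{Unconditional Well-posedness of Rough Cylindrical Jets with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Jet flow, Dirichlet-Neumann operator, normal form, Strichartz estimate.}

\begin{abstract}
Huang and Karakhanyan constructed axisymmetric capillary jets from data in $H^{s+1/2}(\R)\times H^s(\R)$ with $s>5/2$, and proved uniqueness for $s>4$.

We show that the problem is locally well-posed for every $s>3/2$. Solutions exist for data of any size, are unique without any auxiliary condition, and depend continuously on the data. In this range the velocity need not be Lipschitz and the curvature need not be bounded. The threshold is half a derivative above scaling, and half a derivative below the best one known for planar capillary waves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

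\section{Introduction}

The theory of the break-up of a liquid column, begun by Plateau and Rayleigh \cite{Ra}, presupposes that a disturbed cylinder of liquid has a definite motion. Huang and Karakhanyan \cite{HK} constructed this motion for axisymmetric disturbances in Sobolev spaces in which the velocity is Lipschitz. We do so in those in which the velocity is merely bounded.

The fluid occupies $\Omega_\eta=\{0\le r<\eta(t,z)\}\subset\R^3$. Its velocity potential $\Psi(t,z,r)$ is harmonic and has trace $\psi$ on the free boundary. Put
\[
\zeta=\eta_z,\qquad g=\sqrt{1+\zeta^2},\qquad G[\eta]\psi=(\Psi_r-\zeta\Psi_z)|_{r=\eta}.
\]
In terms of the Dirichlet-Neumann (DN) operator $G[\eta]$, the motion is governed by Zakharov's system
\begin{equation}\label{zak}
\left\{\begin{aligned}
&\eta_t=G[\eta]\psi,\\
&\psi_t+\frac{\psi_z^2}{2}-\frac{(\zeta\psi_z+G[\eta]\psi)^2}{2g^2}=\d_z\Big(\frac{\zeta}{g}\Big)-\frac1{\eta g}+\frac1R .
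\end{aligned}\right.
\end{equation}
Here $R>0$ is the radius at infinity. This is the system of \cite{HK}, with the surface tension coefficient normalized by rescaling $t$ and $\psi$.

\subsection{Main results}
Write $U=(\eta-R,\psi)$ and $\X^s=H^{s+1/2}(\R)\times H^s(\R)$. We assume:
\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item\label{A1} $U_0=(\eta_0-R,\psi_0)\in\X^s$ with $s>\frac32$;
\item\label{A2} $\|U_0\|_{\X^s}\le C_0$ and $\eta_0\ge 1/C_0$, where $C_0\ge1$.
\end{enumerate}

\begin{theorem}[Existence]\label{thm:exist}
There are $T,C>0$, depending only on $s,R,C_0$, such that for all data satisfying \ref{A1}--\ref{A2} the system \eqref{zak} has a solution $U\in C([0,T];\X^s)$ with $\|U(t)\|_{\X^s}\le C$ and $\eta\ge1/(2C_0)$. If $U_0\in\X^\sigma$ for some $\sigma>s$, then $U\in C([0,T];\X^\sigma)$.
\end{theorem}

\begin{theorem}[Uniqueness and stability]\label{thm:uniq}
Let $s>\frac32$.
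\begin{enumerate}[label=\textnormal{(\roman*)}]
\item A distributional solution $U\in L^\infty(0,T';\X^s)$ of \eqref{zak} with $\inf\eta>0$ is determined by its initial value.
\item On the set of data satisfying \ref{A1}--\ref{A2}, the map $U_0\mapsto U$ is continuous from $\X^s$ to $C([0,T];\X^s)$, and
\begin{equation}\label{lip}
\sup_{0\le t\le T}\|U^1(t)-U^2(t)\|_{\X^{-1/4}}\le C\|U^1_0-U^2_0\|_{\X^{-1/4}}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
It follows that a jet can be continued as long as it stays away from the axis and one norm $\X^{s}$, $s>\frac32$, stays bounded. The scaling exponent of the principal part of \eqref{zak} is $s=1$. The range $1<s\le\frac32$ is left open, and we do not claim that $\frac32$ is optimal. We use $s>\frac32$ to bound the velocity, to compensate the loss in the Strichartz estimate, and for the unbalanced interactions in the linearized system. The norm in \eqref{lip} is weaker than the norm $\X^{s-3/2}$ used in \cite{HK} for $s>4$.
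\end{remark}

Let $\beta(t)$ be the norm of $U$ in a H\"older space slightly smaller than $C^{7/4}\times C^{5/4}$. The proof has three main points.
\begin{itemize}
\item[$\mathbf{1^\circ}$] A first order equation for the potential and the stream function expands \eqref{zak}, and also its linearization, into a paradifferential part, products of two waves, and errors of size $\beta^2$. Normal forms remove the products.
\item[$\mathbf{2^\circ}$] The frequency with respect to arclength, corrected by a Doppler shift, is conserved up to errors of size $\beta^2$. This gives both the energy estimates and a Strichartz estimate, which puts $\beta$ in $L^2_t$ when $s>\frac32$.
\item[$\mathbf{3^\circ}$] Every solution is of class $C^1$ in the norm of \eqref{lip}. This yields uniqueness with no dispersive information on the competing solution.
\end{itemize}

\subsection{Water waves}
For planar capillary waves, in the same scale of spaces, Alazard, Burq and Zuily \cite{ABZ} proved well-posedness for $s>\frac52$. Strichartz estimates lowered this to $s>\frac{47}{20}$ \cite{dPN} and to $s>\frac94$ \cite{Ng}; see also \cite{Ai}. The lowest threshold we know is $s>2$, due to Wan \cite{Wan}, whose index is our $s-1$. There a low order norm is assumed small, and for $s\le\frac52$ uniqueness holds among limits of regular solutions.

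Several ideas below come from this literature. Energy estimates controlled by the square of a weak norm are the balanced estimates of Ai, Ifrim and Tataru \cite{AIT}, which \cite{Wan} adapts to surface tension; normal forms for dispersive equations go back to Shatah \cite{Sh}. Alinhac's good unknown and the symmetrizer are used as in \cite{AM,ABZ}. For the role of arclength see \cite{HLS,ABZ2}, and for Strichartz estimates on time intervals of length $\la^{-1/2}$ see \cite{ABZ2,Ng}. We also use the counting of overlapping wave packets from \cite{ST}, Tao's frequency envelopes \cite{Tao}, and, in $\mathbf{3^\circ}$, the error estimate for Lipschitz semigroups from the theory of conservation laws \cite{Br}.

\subsection{Historic remarks}
After \cite{HK}, Yang \cite{Ya} proved existence, uniqueness and continuous dependence for $s>3$ without assuming axial symmetry. Shao and Yang \cite{SY} constructed the invariant manifolds of the Rayleigh-Plateau instability at high regularity. To our knowledge, $s>\frac52$ has remained the existence threshold for \eqref{zak}. The only result on the evolution that we take from these works is the following one, \cite[Theorems 1.1 and 1.3]{HK}; see also \cite[Theorem 1.1 and Section 5]{Ya}.

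\begin{theorem}[Regular solutions]\label{thm:reg}
Let $\sigma>4$. Data with $\|U_0\|_{\X^\sigma}\le C_0$ and $\eta_0\ge1/C_0$ have unique solutions in $C([0,T];\X^\sigma)$, where $T=T(\sigma,R,C_0)>0$. On this set of data the solution map is Lipschitz from $\X^{\sigma-3/2}$ to $C([0,T];\X^{\sigma-3/2})$.
\end{theorem}

\subsection{Organization of paper}
Section \ref{sec:DN} contains the elliptic estimates. The system is paralinearized in Section \ref{sec:para}. In Section \ref{sec:sym} it is symmetrized and its quadratic terms are removed. The a priori estimate, Theorem \ref{thm:apriori}, is proved in Section \ref{sec:apriori}, and the main theorems in Section \ref{sec:cauchy}. Appendix \ref{app} collects three lemmas of paradifferential calculus.

\section{DN operator for rough surfaces of revolution}\label{sec:DN}

The main results of this section are Propositions \ref{prop:ell} and \ref{prop:wave}.

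\subsection{Notations}
Frequencies $\la,\mu,\nu\ge1$ are dyadic, $u=\sum_\nu u_\nu$ is the inhomogeneous Littlewood-Paley decomposition in $z$, and $D=-i\d_z$. We write $O_p(x)$ for a function whose $L^p_z$ norm is $\les x$, and
\[
|(u,u')|_{\nu,p}=\nu\|u_\nu\|_p+\nu^{1/2}\|u'_\nu\|_p .
\]
Fix $0<\delta<\frac1{100}$ and $s_0=\frac32+2\delta$. In Sections \ref{sec:DN}--\ref{sec:apriori}, $U\in C([0,T];\X^{10})$ is a solution with $T\le1$ and
\begin{equation}\label{M}
\|U(t)\|_{\X^{s_0}}\le M,\qquad \eta\ge1/M .
\end{equation}
Let $\beta(t)\ge1$ be any continuous function with $|U|_{\nu,\infty}\le\nu^{-3/4-\delta}\beta$, and put
\[
\ep_\nu=\min\{\nu^{-3/4}\beta,\ \nu^{-1/2}\}.
\]
Thus $\nu^{3/4}\ep_\nu\in[1,\beta]$ is nondecreasing and $\nu^{1/2}\ep_\nu\le1$ is nonincreasing. By Bernstein's inequality,
\begin{equation}\label{basic}
|U|_{\nu,\infty}\les\nu^{-\delta}\ep_\nu,\qquad |U|_{\nu,2}\les\nu^{-1-\delta}.
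\end{equation}

We estimate the nonlinear and the linearized system together. The unknown is $\dot U=(h,\dot\psi)$. For $p\in\{2,\infty\}$, an \emph{envelope} is a positive sequence $\alpha_\nu$, possibly depending on time, with $|\dot U|_{\nu,p}\les\alpha_\nu$ and the following properties.
\begin{itemize}
\item[(N)] Here $\dot U=U$, and for any quantity $u$ we let $\dot u$ be $u$ minus its value at infinity. We require that $\alpha_1\ge1$, that $\nu^{1/2+\delta}\alpha_\nu$ is nonincreasing, and that $\nu^N\alpha_\nu$ is nondecreasing for a fixed $N\ge2$.
\item[(L)] Here $\dot U\in C([0,T];\X^8)$ solves the linearized system, and $\dot u$ is the derivative of $u$ in the direction $\dot U$. We require $\|\dot U\|_{\X^{-1/4}}\les\alpha_1$ and
\[
(\nu/\mu)^{3/4-\delta/4}\le\alpha_\nu/\alpha_\mu\le(\nu/\mu)^{3/4+\delta/4}\qquad(\mu\le\nu).
\]
\end{itemize}
The right sides of \eqref{basic} are envelopes of type (N), which we call \emph{basic}. A quantity $u$ has \emph{order} $k$ if $\|\dot u_\nu\|_p\les\nu^k\alpha_\nu$ for all envelopes of type (N). Quantities of order at most $\frac12$ are bounded. Implicit constants depend on $R,M,\delta,N$, and never on $\beta$ or on higher norms.

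A \emph{cutoff} at frequency $\la$ is an operator $P=\varphi(D/\la)$ with $\varphi\in C_c^\infty(\R\setminus\{0\})$. It is positive or negative if the support of $\varphi$ is. By $P'$ we denote a cutoff of the same sign which equals $1$ near the support of $P$. Only finitely many profiles $\varphi$ occur. With $\Lambda$ large in terms of these, put
\[
u^\flat=u_{\le\la/\Lambda},\qquad u^\sharp=u-u^\flat,\qquad \ep=\ep_\la,\qquad\alpha=\alpha_\la .
\]
Whenever cutoffs are used, $\la$ exceeds a large constant $\la_0$. An operator is $O(x)$ if its kernel is $\les_k x\la\langle\la(z-z')\rangle^{-k}$ for all $k$. We use the Weyl quantization $\Op$, and $\{q,q'\}=q_\xi q'_z-q_zq'_\xi$.

\begin{definition}
A symbol $q(t,z,\xi)$ is \emph{slow} at frequency $\la$ if
\[
q,\qquad(\la\ep)^{-1}q_z,\qquad(\la^{3/4}\beta)^{-1}q_t
\]
remain bounded after any number of applications of $\la^{-1}\d_z$ and $\la\d_\xi$. A \emph{slow operator} is $\Op(q)$ composed on both sides with cutoffs. A \emph{wave} at frequency $\nu$ is a function
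\[
\dot w_\nu=S_1(\nu h)+S_2(\nu^{1/2}\dot\psi),
\]
where $S_1,S_2$ are slow operators at frequency $\nu$. In case (N) we also write $w_\nu$. We call $\dot u$ \emph{wave-like of order $k$} if $\dot u_\nu=\nu^k\big(\dot w_\nu+O_p(\ep_\nu\alpha_\nu)\big)$, with waves that do not depend on $p$ or on the envelope. For $\nu\le\la_0$ we take $\dot w_\nu=0$.
\end{definition}

Slow operators are $O(1)$ and are closed under composition. Up to $O(\ep)$, composition amounts to multiplication of the symbols.

\subsection{The equation posed in a flat strip}
Let $\Theta=\int_0^rr'\Psi_z\,dr'$ be the stream function and $\vartheta$ its trace. Let $V,B$ be the traces of $\Psi_z,\Psi_r$, and put
\[
v=V-iB,\qquad\omega=\psi_z-i\eta_t=(1+i\zeta)v,\qquad a=g^{-3/2}.
\]
Since $\Theta_r=r\Psi_z$ and $\Theta_z=-r\Psi_r$, the system \eqref{zak} becomes
\begin{equation}\label{zak2}
\eta\eta_t+\vartheta_z=0,\qquad
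\psi_t+\frac12\Re\frac{\omega^2}{1+i\zeta}=\d_z\Big(\frac\zeta g\Big)-\frac1{\eta g}+\frac1R .
\end{equation}
At each time choose a function $\chi(z,r)$ with all derivatives $\les1$, equal to $1$ for $r\ge\eta-\frac1{8M}$ and to $0$ for $r\le\eta-\frac3{4M}$. A function of $r-\tilde\eta(z)$, with $\tilde\eta$ a mollification of $\eta$, will do. It is not varied in case (L). Define
\[
F(z,y)=\chi\cdot(r^{1/2}\Psi+ir^{-1/2}\Theta)\big|_{r=\eta(z)+y},\qquad y\le0,
\]
extended by zero. A direct computation gives
\begin{equation}\label{CR}
(1+i\zeta)F_y+DF=\rho\bar F+\Pi .
\end{equation}
Here $\rho(r)$ is smooth and bounded and equals $1/(2r)$ on the support of $\chi$, and $\Pi(z,r)=(\chi_r-i\chi_z)(r^{1/2}\Psi+ir^{-1/2}\Theta)$. Both are evaluated at $r=\eta+y$. In case (L),
\begin{equation}\label{CRL}
(1+i\zeta)\dot F_y+iF_yh_z+D\dot F=\rho\overline{\dot F}+(\rho_r\bar F+\Pi_r)h+\dot\Pi,
\end{equation}
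where $\dot\Pi$ is the variation at fixed $(z,r)$. On $y=0$,
\begin{equation}\label{trace}
F=\eta^{1/2}\psi+i\eta^{-1/2}\vartheta,\qquad F_y=i\eta^{1/2}v+\bar F/(2\eta).
\end{equation}

\begin{lemma}\label{lem:base}
For every $k$ we have $\|F\|_{W^{1,\infty}}+\|F\|_{L^2}+\|\Pi\|_{H^k(\R^2)}\les_k1$. In case (L), $\|\dot F\|_{L^2_yH^{-1}_z}+\|\dot\Pi\|_{H^k(\R^2)}\les_k\alpha_1$.
\end{lemma}

\begin{proof}
The Dirichlet principle and Poincar\'e's inequality bound $\Psi$ in $H^1$. The functions $\eta,\psi$ are bounded in $C^{1,\delta}$, so the maximum principle and the local $C^{1,\delta}$ boundary estimate \cite[Corollary 8.36]{GT} bound $\Psi$ in $W^{1,\infty}$. The support of $\Pi$ is away from the free boundary, where interior regularity applies. This proves the first claim.

The variation $\dot\Psi$ at fixed $(z,r)$ is harmonic with trace $\dot\psi-Bh$, whose $H^{-1/4}$ norm is $\les\alpha_1$. Let $\Delta\phi=f$ in $\Omega_\eta$, with $f\in L^2$ axisymmetric and $\phi=0$ on the boundary. Integration by parts gives
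\[
\|\nabla^2\phi\|_2^2=\|f\|_2^2-\int_{\d\Omega_\eta}\Big(\frac1{\eta g}-\d_z\frac\zeta g\Big)|\nabla\phi|^2 .
\]
The curvature is bounded in $L^\infty_z+L^2_z$. The square of the $L^4_z$ norm of the trace of $\nabla\phi$ is $\les\|\phi\|_{H^2}^{3/2}\|\phi\|_{H^1}^{1/2}$. Hence $\|\phi\|_{H^2}\les\|f\|_2$, and the trace of $\eta(\phi_r-\zeta\phi_z)$ has $H^{1/4}$ norm $\les\|f\|_2$. By Green's formula, $\|\dot\Psi\|_{L^2}\les\alpha_1$. This bounds $\dot\Pi$. It also bounds $\dot F$, because with $I=\int_0^rr'\dot\Psi\,dr'$ we have $\dot\Theta(z,\eta+y)=\d_z[I(z,\eta+y)]-\zeta I_r$.
\end{proof}

\subsection{Alinhac's good unknown and elliptic estimates}
Let $\|\cdot\|_*$ be the norm of $L^2_yL^p_z$, with $O_*$ defined accordingly. Put
\[
W=\dot F-F_y^\flat h,\qquad c=\frac1{1+i\zeta^\flat},\qquad
\mathcal N=\begin{cases}\zeta^\sharp F_y^\sharp&\text{in case (N)},\\ \zeta^\sharp\dot F_y+F_y^\sharp h_z&\text{in case (L)}.\end{cases}
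\]
For a cutoff $P$ of one sign, with $P'=\tilde\varphi(D/\la)$, let $E(\tau)=\Op(\tilde\varphi(\xi/\la)e^{\tau c\xi})$ for $\tau\xi\le0$. Since $\Re c\gtrsim1$,
\begin{equation}\label{E}
E(\tau)=O(e^{-\la|\tau|/C}),\qquad \d_\tau E(\tau)-E(\tau)cD=O(\la\ep e^{-\la|\tau|/C}).
\end{equation}

\begin{proposition}\label{prop:ell}
In both cases,
\begin{equation}\label{ell1}
\nu\|\dot F_\nu\|_*+\|\d_y\dot F_\nu\|_*+\nu^{1/2}\|\dot F_\nu(0)\|_p\les\alpha_\nu,
\end{equation}
\begin{equation}\label{Weq}
P\{(1+i\zeta^\flat)W_y+DW\}=P\{\rho^\flat\bar W-i\mathcal N\}+e_1+e_2,
\end{equation}
where $\|e_1\|_*\les\ep^2\alpha$ and $\sup_y\|e_2\|_p\les\la^{-1}\alpha$. If $P$ is positive, then
\begin{equation}\label{ell2}
\la\|PW\|_*+\|PW_y\|_*+\la^{1/2}\|PW(0)\|_p\les\ep\alpha .
\end{equation}
If $P$ is negative, then
\begin{equation}\label{ell3}
PW(y)=2E(-y)P\Re W(0)+O_*(\la^{-1}\ep\alpha).
\end{equation}
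For either sign, $P\dot F_y=-cDPW+O_*(\ep\alpha)$.
\end{proposition}

\begin{proof}
Let $\mA=1+\sup_\nu\nu\|\dot F_\nu\|_*/\alpha_\nu$. We may assume that it is finite: in case (N), add $\tau\nu^{-2}$ to $\alpha_\nu$ and let $\tau\to0$ at the end. We treat first the basic envelope with $p=\infty$, then all of case (N), then case (L). Each stage uses the earlier ones.

\emph{Step 1: Normal derivatives.} Divide \eqref{CR} or \eqref{CRL} by $1+i\zeta$. This gives $\|\d_y\dot F_\nu\|_*\les\mA\alpha_\nu$. In case (L) we use Lemma \ref{lem:prod}. In case (N) we use the paraproduct decomposition and the boundedness of $\nabla F$. Differentiating \eqref{CR} in $y$ and dividing again,
\[
\|\d_y^2F_\nu\|_{L^2_yL^\infty_z}\les\mA\nu^{1-\delta}\ep_\nu ;
\]
the high-high terms are summable because $\nu\ep_\nu^2\le1$. Moreover
\begin{equation}\label{bracket}
(1+i\zeta^\flat)F^\flat_{yy}+DF_y^\flat=i\big(\zeta^\flat F_{yy}^\flat-(\zeta F_{yy})^\flat\big)+\d_y(\rho\bar F+\Pi)^\flat .
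\end{equation}
By \eqref{comm}, the first term on the right is $\les\mA\la\ep^2$ in $L^2_yL^\infty_z$. The second is bounded.

\emph{Step 2: The equation for $W$.} Split the coefficients in \eqref{CR} or \eqref{CRL} into their $\flat$ and $\sharp$ parts:
\[
P\{(1+i\zeta^\flat)\dot F_y+iF_y^\flat h_z+D\dot F\}=P\{\rho^\flat\overline{\dot F}-i\mathcal N\}+e_1+e_2 .
\]
In case (N) the omitted terms are $P(\rho^\sharp\bar F)$ and $P\Pi$. They are of type $e_2$, since composition preserves the order $-1$ of $\eta$. In case (L) we have $\|h\|_p\les\alpha_1$ and $\|\dot F\|_*\les\mA\alpha_1$, with $\alpha_1\le\alpha$. So $\rho^\sharp\overline{\dot F}=O_*(\mA\la^{-1}\ep\alpha)$, while $\dot\Pi$ and Lipschitz multiples of $h$ contribute to $e_2$. Now substitute $\dot F=W+F_y^\flat h$. The terms with $h_z$ cancel, and $h$ is multiplied by \eqref{bracket} and by a bounded function. This proves \eqref{Weq}, for the moment with $\|e_1\|_*\les\mA\ep^2\alpha$. All terms vanish for $y\le-1$.

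\emph{Step 3: Integration in $y$.} The function $u=PW$ satisfies $u_y+cDu=cf$, where $f$ is the right side of \eqref{Weq} plus $i[\zeta^\flat,P]P'W_y$. Thus $\|f\|_*\les\mA\ep\alpha$. By \eqref{E},
\begin{equation}\label{duh}
\d_{y'}\big[E(y'-y)u(y')\big]=E(y'-y)cf(y')+O(\la\ep e^{-\la|y-y'|/C})u(y').
\end{equation}
For positive $P$, integrate over $y'<y$ and use Young's inequality. This gives \eqref{ell2} with an extra factor $\mA$. For negative $P$, integrate over $y<y'<0$ and write $W(0)=2\Re W(0)-\overline{W(0)}$. This gives \eqref{ell3} with a factor $\mA$ in the error. By \eqref{trace} and the boundedness of $F_y$, $P\Re W(0)=O_p(\la^{-1/2}\alpha)$. Therefore
\[
\la\|\dot F_\la\|_*\les(1+\mA\la^{-1/2})\alpha .
\]
Lemma \ref{lem:base} covers the frequencies below a large constant, so $\mA\les1$. The trace bound in \eqref{ell1} follows from the other two. The last assertion follows from the equation for $u$ and $P(F_{yy}^\flat h)=O_*(\ep\alpha)$.
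\end{proof}

\subsection{Boundary values}
By \eqref{ell1}, \eqref{trace}, \eqref{zak2} and Lemma \ref{lem:taylor}, the quantities $\vartheta,\omega,v,\psi_t$ have orders $-\frac12,\frac12,\frac12,1$. In case (L), Lemma \ref{lem:prod} gives $\|\dot\vartheta_\nu\|_p\les\nu^{-1/2}\alpha_\nu$ and $\|\dot\omega_\nu\|_p\les\nu^{1/2}\alpha_\nu$. In particular
\begin{equation}\label{holder}
\|a\|_{C^{3/4}}+\|V\|_{C^{1/4}}\les\beta,\qquad\|\eta_t\|_{H^{(1+\delta)/2}}+\|\psi_t\|_{L^2}\les1 .
\end{equation}
Define
\begin{gather*}
\sV-i\sB=\frac{\omega^\flat}{1+i\zeta^\flat},\qquad\sg=\sqrt{1+(\zeta^\flat)^2},\qquad\sa=\sg^{-3/2},\\
H=(\eta^\flat)^{1/2}P'h,\qquad Q=(\eta^\flat)^{1/2}P'\dot\psi-\sB H,\qquad Y=(\eta^\flat)^{-1/2}P'\dot\vartheta-\sV H .
\end{gather*}

\begin{lemma}
For every cutoff $P$,
\begin{gather}
P\Re W(0)=PQ+O_p(\la^{-1/2}\ep^2\alpha),\qquad P\Im W(0)=PY+O_p(\la^{-1/2}\ep^2\alpha),\label{W0}\\
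P\Big\{H_t+(\sV H)_z+Y_z+\frac{\zeta^\flat}{2\eta^\flat}Y\Big\}=O_p(\la^{1/2}\ep^2\alpha).\label{kin}
\end{gather}
\end{lemma}

\begin{proof}
In case (L), differentiate the first identities of \eqref{trace} and \eqref{zak2}, and discard the $\sharp$ parts of the coefficients. The errors are estimated by Lemma \ref{lem:prod} with
\[
(k,l)=(-1,-\tfrac12),\ (-\tfrac12,-1)\qquad\text{and}\qquad(k,l)=(-1,\tfrac12),\ (\tfrac12,-1)
\]
respectively. They are acceptable because $\la^{-3/4}\le\ep$. In case (N), apply \eqref{taylor} to $(\eta,\psi,\vartheta)$ with the envelope $\nu^{-1/2}\alpha_\nu$, and expand $\eta\eta_t$ directly. Each quadratic term contains $\eta^\sharp=O_\infty(\la^{-1}\ep)$ and is acceptable too.

Next subtract $F_y^\flat h$, using \eqref{trace}. By \eqref{trunc}, truncation commutes with smooth functions of $(\eta,\psi,\vartheta,\zeta,\la^{-1/2}\omega)$ up to $O_\infty(\ep^2)$. The terms containing $\psi^\flat h$ and $\vartheta^\flat h$ cancel, which gives \eqref{W0}. The kinematic equation has become $P\{\d_t(\eta^\flat P'h)+\dot\vartheta_z\}=O_p(\la^{1/2}\ep^2\alpha)$. Multiply it by $(\eta^\flat)^{-1/2}$, as Remark \ref{rem:local} allows. The result differs from \eqref{kin} by $\sB H/(2\eta^\flat)=O_p(\la^{-1}\alpha)$.
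\end{proof}

\begin{proposition}\label{prop:wave}
Smooth functions of $(\eta^\flat,\zeta^\flat,\la^{-1/2}\omega^\flat)$ are slow. In both cases $\dot\omega$ is wave-like of order $\frac12$, and
\begin{equation}\label{Fwave}
\d_y\dot F_\nu=\nu^{1/2}e^{\nu y/C}\dot w_\nu(y)+O_*(\ep_\nu\alpha_\nu)
\end{equation}
with waves whose bounds are uniform in $y$. Smooth functions of $(\eta,\zeta)$, and $v$, $v^2$, $\psi_t$, are wave-like of orders $0,\frac12,1,1$. Moreover
\begin{equation}\label{omt}
\d_t\omega_\nu=\nu^2w_\nu+O_\infty(\nu^{5/4}\beta\ep_\nu).
\end{equation}
For positive $P$,
\begin{equation}\label{onesided}
P\dot\omega-iv\,Ph_z=O_p(\la^{1/2}\ep\alpha),\qquad\text{and in case (N)}\quad Pv=O_p(\la^{1/2}\ep\alpha).
\end{equation}
\end{proposition}

\begin{proof}
The time derivative $U_t$ falls under case (L), with $p=\infty$ and $\alpha_\nu=\nu^{3/4}\beta$. Hence $\|\d_t\zeta_\nu\|_\infty+\nu^{-1/2}\|\d_t\omega_\nu\|_\infty\les\nu^{3/4}\beta$, which proves the first claim. Then \eqref{Fwave} follows from Proposition \ref{prop:ell} and \eqref{W0}.

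For positive $P$, \eqref{ell2} and \eqref{W0} give $PY=iPQ+O_p(\la^{-1/2}\ep\alpha)$. By \eqref{kin},
\[
Ph_t=DP\dot\psi-\sB DPh-\sV Ph_z+O_p(\la^{1/2}\ep\alpha).
\]
As $h_t$ is real, it is wave-like, and so is $\dot\omega$. The same formula gives the first part of \eqref{onesided}. Now apply \eqref{taylor} to $(\eta,\zeta,\la^{-1/2}\omega)$, where the quadratic term is $O_p(\ep\alpha)$. This shows that the other quantities are wave-like, and that $Pv=c(P\omega-ivP\zeta)+O_p(\la^{1/2}\ep\alpha)$, which completes \eqref{onesided}. Finally, the choice $\dot U=U_t$ gives
\[
\d_t\omega_\nu=\nu^{3/2}S_1\eta_t+\nu S_2\psi_t+O_\infty(\nu^{5/4}\beta\ep_\nu).
\]
Since $\eta_t$ and $\psi_t$ are wave-like, \eqref{omt} follows.
\end{proof}

The change of arclength in time is described by the paraproduct
\[
b=\sum_{\nu\ge16}(\zeta/g)_{\le\nu/16}\,\d_t\eta_\nu .
\]
Put $\bu=(\eta^\flat,\zeta^\flat,\la^{-1/2}\omega^\flat,\la^{-1/2}b^\flat)$. Let $\varpi,\varpi'$ stand for any of the functions $\Re\omega^\flat,\Im\omega^\flat,b^\flat$.

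\begin{lemma}\label{lem:coef}
The functions $\varpi$ are bounded, smooth functions of $\bu$ are slow, and $\sg_t=b^\flat_z+O_\infty(\beta^2)$. Each of $\bu_{zz}$, $\varpi_t$, $\varpi\varpi'_z$ and $\varpi\varpi'\zeta^\flat_z$ has the form
\begin{equation}\label{osc}
\sum_{\mu\les\la}\mu^2w_\mu+O_\infty(\la^{5/4}\beta\ep).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:prod} with the envelope $\nu^{3/4}\beta$, we have $\d_t(\zeta/g)_{\le\nu/16}=O_\infty(\nu^{3/4}\beta)$. So this coefficient is slow at frequency $\nu$. Hence $b$ is wave-like of order $\frac12$ and satisfies \eqref{omt}. Up to bounded terms,
\[
g_t-b_z=\sum_{\nu\ge16}\big[(\zeta/g)_{>\nu/16}\,\d_z\d_t\eta_\nu-\d_z(\zeta/g)_{\le\nu/16}\,\d_t\eta_\nu\big],
\]
and each summand is $O_\infty(\nu^{3/2-\delta}\ep_\nu^2)=O_\infty(\nu^{-\delta}\beta^2)$. Also $\sg_t=(g_t)^\flat+O_\infty(\beta^2)$ by \eqref{trunc} and \eqref{comm}.

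For $\bu_{zz}$ and $\varpi_t$, \eqref{osc} follows by summing over dyadic pieces. In $\varpi\,\d_z\varpi'_\mu$ write $\varpi=\varpi_{\le\mu/\Lambda}+O_\infty(\mu^{1/2}\ep_\mu)$, and note that $\mu^{-1/2}\varpi_{\le\mu/\Lambda}$ is slow at frequency $\mu$. The result is $\mu^2w_\mu+O_\infty(\mu^2\ep_\mu^2)$. The last function is $O_\infty(\la\ep)$.
\end{proof}

\section{Paralinearization of Zakharov's system}\label{sec:para}

From now on $p=2$ in case (L). The remainders in the paralinearization are too large for a direct energy estimate, so we record their structure.

\begin{definition}\label{def:R}
The class $\mR$ consists of sums of the following terms.
\begin{enumerate}[label=(R\arabic*)]
\item Sums $\sum_{\nu,\nu'}\kappa\,S(w_\nu\dot w_{\nu'})$, with $S$ slow at frequency $\la$, over the ranges
\begin{enumerate}[label=(\alph*)]
\item $\nu\les\nu'\sim\la$, with $\kappa=(\nu/\la)^2$;
\item $\nu\sim\nu'\gtrsim\la$, with $\kappa=\nu/\la$ in case (N) and $\kappa=1$ in case (L);
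\item in case (L) only, $\nu'\les\nu\sim\la$, with $\kappa=1$.
\end{enumerate}
Each summand may be an \emph{average}, that is, an integral over time independent parameters with integrable bounds.
\item Functions $O_p(\la^{-3/4}\beta\ep\alpha)$. These include $O_p(\ep^2\alpha)$.
\item In case (L), functions $O_1(\la^{-7/4-\delta}\beta\alpha)$ with spectrum in $|\xi|\les\la$.
\end{enumerate}
\end{definition}

The class is preserved by slow operators. By \eqref{basic}, Lemma \ref{lem:prod} and Bernstein's inequality,
\begin{equation}\label{crude}
\text{every element of $\mR$ is }O_p(\la^{-3/4}\beta\alpha).
\end{equation}
The same estimates show that changing a factor at frequency $\mu$ in (R1) by $\ep_\mu$ times its envelope changes the sum by $O_p(\ep^2\alpha)$. So dyadic pieces of wave-like quantities may be used in place of waves.

\subsection{Paralinearization of the DN operator}

\begin{theorem}\label{thm:DN}
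For positive $P$,
\[
P\Big\{H_t+(\sV H)_z-\Big(D-\frac1{2\eta^\flat}\Big)Q\Big\}\in\la^{1/2}\mR .
\]
\end{theorem}

\begin{proof}
Integrate \eqref{duh} with $y=0$. By \eqref{ell2} for $P$ and $P'$, the commutator in $f$ and the last term of \eqref{duh} contribute $O_p(\la^{-1/2}\ep^2\alpha)$. So do $e_1$ and $e_2$. Thus
\[
PW(0)=\int_{-\infty}^0E(y)\,c\,P\{\rho^\flat\bar W-i\mathcal N\}\,dy+O_p(\la^{-1/2}\ep^2\alpha).
\]
Insert \eqref{Fwave} in $\mathcal N$. Since $\int_{-\infty}^0\nu^{1/2}e^{(\la+\nu)y/C}dy\les\la^{-1/2}$ for all $\nu$, the contribution of $\mathcal N$ lies in $\la^{-1/2}\mR$.

In the other term, $\rho^\flat=1/(2\eta^\flat)+O_\infty(|y|+\ep)$. Conjugating \eqref{ell3} shows that $P\bar W(y)$ is obtained from $2PQ$ by the symbol $e^{y\bar c\xi}$, up to $O_*(\la^{-1}\ep\alpha)$. These errors, and those from composing the symbols, contribute $O_p(\la^{-3/2}\ep\alpha)$. Since
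\[
\int_{-\infty}^0\frac{c}{\eta^\flat}\,e^{y(c+\bar c)\xi}\,dy=\frac{1-i\zeta^\flat}{2\eta^\flat\xi},
\]
we get from \eqref{W0}
\[
PY-iPQ+\frac{i+\zeta^\flat}{2\eta^\flat}D^{-1}PQ\in\la^{-1/2}\mR .
\]
Substitute this in \eqref{kin}. The two terms $\pm i\zeta^\flat Q/(2\eta^\flat)$ cancel, and the remaining errors are $O_p(\la^{-1/2}\ep\alpha)$.
\end{proof}

\begin{remark}
Thus the symbol of order zero of $G[\eta]$ is $-(1+i\zeta\operatorname{sgn}\xi)/(2\eta)$. It differs from the symbol in the 2023 version of \cite{HK}. The two agree once the term $\d_yA^{(1)}$ is included in the factorization of the Laplacian made there.
\end{remark}

\subsection{Paralinearization of the dynamic equation}

\begin{proposition}\label{prop:dyn}
For positive $P$,
\[
P\{Q_t+\sV Q_z-(\sa^2H_z)_z\}\in\la\mR .
\]
Moreover, for $p=2$ and all $\nu\ge1$,
\begin{equation}\label{Ut}
|\dot U_t|_{\nu,2}\les\nu^{3/2}\beta\alpha_\nu .
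\end{equation}
\end{proposition}

\begin{proof}
Let $D_t=\d_t+\sV\d_z$. We first claim that
\begin{equation}\label{dyn1}
P\big\{D_tP'\dot\psi-\sB D_tP'h-(\eta^\flat)^{-1}\d_z(\eta^\flat\sa^2P'h_z)\big\}\in\la\mR .
\end{equation}
The linearization of the second equation in \eqref{zak2} is
\begin{equation}\label{dynL}
\dot\psi_t+\Re\Big(v\dot\omega-\frac i2v^2h_z\Big)=(a^2h_z)_z+\frac{a^2\zeta}{\eta}h_z+\frac h{\eta^2g},
\end{equation}
and the real part equals $V\dot\psi_z-B(h_t+Vh_z)$.

\emph{Case (N).} Apply \eqref{taylor} to $(\eta,\zeta,\la^{-1/2}\omega)$. The linear terms are those of \eqref{dynL} with truncated coefficients, and the last of them is $O_p(\la^{-1}\alpha)$. The quadratic terms are of type (R1)(b) by Proposition \ref{prop:wave}.

\emph{Case (L).} The $\flat$ parts of the coefficients in \eqref{dynL} give the left side of \eqref{dyn1}, by \eqref{trunc}. The $\sharp$ parts give terms of types (R1)(b), (R1)(c) and (R2), with the exception of
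\begin{equation}\label{hh}
\sum_{\nu\sim\nu'\gg\la}P\Re\Big(v_\nu\dot\omega_{\nu'}-\frac i2(v^2)_\nu\d_zh_{\nu'}\Big).
\end{equation}
Here we need a cancellation. Let superscripts $\pm$ denote the positive and negative frequency parts. Only opposite signs contribute to \eqref{hh}. By \eqref{taylor} for $\nu^{-1/2}v$, we have $(v^2)^\pm_\nu=2v\,v_\nu^\pm+O_2(\nu^{-\delta}\ep_\nu)$. So, up to $O_1(\nu^{-\delta}\ep_\nu\alpha_\nu)$, the terms to be estimated are
\[
v_\nu^\pm\,\big(\dot\omega^\mp_{\nu'}-iv\,\d_zh^\mp_{\nu'}\big).
\]
The two factors are $O_2(\nu^{-1/2-\delta})$ and $O_2(\nu^{1/2}\alpha_\nu)$. By \eqref{onesided}, the one with the sign $+$ gains a factor $\ep_\nu$. Hence \eqref{hh} has $L^1$ norm
\[
\les\sum_{\nu\gg\la}\nu^{-3/4-\delta}\beta\alpha_\nu\les\la^{-3/4-\delta}\beta\alpha,
\]
and is $\la$ times a term (R3). This proves \eqref{dyn1}. The same bounds, used without the wave structure, give \eqref{Ut}, also at low frequencies.

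Now multiply \eqref{dyn1} by $(\eta^\flat)^{1/2}$. The result differs from the asserted expression by $(D_t\sB)H$, by a bounded multiple of $Q$, and by $O_\infty(\la\ep)H$. The last two are $O_p(\la^{-1/2}\alpha)$. The function $D_t\sB$ is a combination of $\varpi_t$, $\varpi\varpi'_z$, $\varpi\varpi'\zeta_z^\flat$ whose coefficients are smooth functions of $\zeta^\flat$. By \eqref{osc}, the first term is $\la$ times a sum of terms (R1)(a) and (R2).
\end{proof}

\section{Symmetrizer and normal forms}\label{sec:sym}

The aim of this section is the reduced equation \eqref{Zeq}. Let $\Sigma$ be the class of symbols $\Gamma(\bu,\xi/\la)$, with $\Gamma$ uniformly smooth and $\xi/\la$ confined to a compact subset of $(0,\infty)$. An operator is \emph{residual} if it is the sum of an operator $O(\la^{-3/4}\beta\ep)$ and of averages of $\sum_{\mu\les\la}(\mu/\la)^2Sw_\mu S'$, with $S,S'$ slow. Residual operators map waves into $\mR$.

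Fix $\varphi_1\in C_c^\infty(0,\infty)$ equal to $1$ on a large interval. In this section $P$ is supported in the interior of that interval, and the cutoff $P'$ in $H,Q$ equals $1$ near the support of $\varphi_1$.

\subsection{Symmetrized system}
Put
\begin{gather*}
\ell_1=\xi-\frac1{2\eta^\flat},\qquad\ell_2=\sa^2\xi^2,\qquad m=(\ell_2/\ell_1)^{1/4},\qquad\gamma=(\ell_1\ell_2)^{1/2},\\
A_\pm=\sV\xi\pm\gamma,\qquad\varkappa=\d_t\log m+\{\sV\xi,\log m\}-\tfrac12\sV_z .
\end{gather*}
These symbols, and $1/m$, are multiplied by $\varphi_1(\xi/\la)$ when quantized. Define
\begin{gather*}
f^\pm=\la^{3/4}\big(\Op(m)H\pm i\Op(1/m)Q\big),\\
\mP_\pm=\d_t+i\Op(A_\pm),\qquad\mL_\pm=\d_t+V\d_z\pm ia|D|^{3/2}.
\end{gather*}
The operator $\Op(A_\pm)$ is bounded and self-adjoint on $L^2$. The symbol $\varkappa$ is a combination of $\varpi_z$, $\varpi\zeta^\flat_z$ and $\varpi$ with coefficients in $\Sigma$. By \eqref{holder}, on functions with spectrum in $|\xi|\sim\la$,
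\begin{equation}\label{slowcomm}
[\mL_\pm,S],\quad\mP_\pm P-P\mL_\pm,\quad P\mP_\pm-\mL_\pm P\quad\text{ are }O(\la^{3/4}\beta)
\end{equation}
for every slow operator $S$. The last bound needs no assumption on the spectrum.

\begin{proposition}\label{prop:sym}
We have $P\{\mP_\pm f^\pm-\Op(\varkappa)f^\mp\}\in\la^{3/2}\mR$.
\end{proposition}

\begin{proof}
Note that $\sV\d_z=i\Op(\sV\xi)-\frac12\sV_z$ and $-\d_z\sa^2\d_z=\Op(\ell_2)+\frac14(\sa^2)_{zz}$. So, after $P$ is applied and modulo the remainders, Theorem \ref{thm:DN} and Proposition \ref{prop:dyn} read
\[
(\d_t+i\Op(\sV\xi))H=\Op(\ell_1)Q-\tfrac12\sV_zH,\qquad(\d_t+i\Op(\sV\xi))Q=-\Op(\ell_2)H+\tfrac12\sV_zQ .
\]
Apply $\Op(m)$ to the first equation and $\Op(1/m)$ to the second. The claim follows from Lemma \ref{lem:weyl} and the identities
\[
m\ell_1=\gamma/m,\quad\{m,\ell_1\}=\{\gamma,1/m\},\qquad\ell_2/m=\gamma m,\quad\{1/m,\ell_2\}=\{\gamma,m\}.\qedhere
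\]
\end{proof}

\begin{corollary}\label{cor:split}
Every wave splits as $\dot w_\nu=\dot w_{\nu,+}+\dot w_{\nu,-}+O_p(\ep_\nu\alpha_\nu)$, where $\dot w_{\nu,\pm}$ are waves and $\mL_\pm\dot w_{\nu,\pm}=O_p(\nu^{3/4}\beta\alpha_\nu)$.
\end{corollary}

\begin{proof}
By \eqref{crude} and \eqref{slowcomm}, $\mL_\pm Pf^\pm=O_p(\la^{3/4}\beta\alpha)$. Up to $O_p(\ep\alpha)$, both $\la Ph$ and $\la^{1/2}P\dot\psi$ are sums of slow operators applied to $Pf^\pm$. Use \eqref{slowcomm} again, and take complex conjugates for the negative frequencies.
\end{proof}

\subsection{Normal forms}

\begin{lemma}\label{lem:nf}
Let $u_1,u_2$ have spectra in $|\xi|\sim\nu_1$ and $|\xi|\sim\nu_2$. Let $P_0$ be a cutoff at frequency $\nu_0$, and let $\sigma_0,\sigma_1,\sigma_2$ be signs. Put $\nu=\max\nu_i$, $\mu=\min\nu_i$ and $\Omega_*=\mu\nu^{1/2}$. If $\nu_0\sim\nu_2\gtrsim\nu_1$ and $\sigma_0\ne\sigma_2$, one may instead take $\Omega_*=\nu^{3/2}$. Then
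\[
P_0(u_1u_2)=\mL_{\sigma_0}\mM(u_1,u_2)-\mM(\mL_{\sigma_1}u_1,u_2)-\mM(u_1,\mL_{\sigma_2}u_2)+\mM'(u_1,u_2).
\]
The bilinear operators $\mM$ and $\mM'$ obey H\"older's inequality with constants $\les\Omega_*^{-1}$ and $\les\Omega_*^{-1}\nu^{3/4}\beta$, and $\mM$ has output spectrum in $|\xi|\sim\nu_0$. If $\nu_0\sim\nu_2\sim\la\gtrsim\nu_1$, then $\mM(u_1,\cdot)=O(\Omega_*^{-1}\|u_1\|_\infty)$.
\end{lemma}

\begin{proof}
Let $\Omega=\sigma_0|\xi_1+\xi_2|^{3/2}-\sigma_1|\xi_1|^{3/2}-\sigma_2|\xi_2|^{3/2}$. For $x\ge y>0$,
\[
(x+y)^{3/2}-x^{3/2}-y^{3/2}\ge\tfrac12x^{1/2}y,
\]
and the other choices of signs give at least as large an absolute value. So $|\Omega|\gtrsim\Omega_*$. Take the lowest frequency and one of the high ones as variables. Each derivative of $1/\Omega$ then gains $\mu^{-1}$ or $\nu^{-1}$ respectively. Let $\mM_0$ be the bilinear multiplier $1/(i\Omega)$, localized by $P_0$ and by cutoffs equal to $1$ near the spectra of $u_1,u_2$. Its kernel has mass $\les\Omega_*^{-1}$. It decays rapidly when the two points carrying the high frequencies are more than $\nu^{-1}$ apart, or the third point is more than $\mu^{-1}$ from them.

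We may assume $\nu_2\sim\nu$. Put $\tilde a=(1/a)_{\le\nu_2/C}$ with $C$ large, $\tilde u=\tilde au_2$, and $\mM(u_1,u_2)=\mM_0(u_1,\tilde u)$. Commuting $\mL_{\sigma_2}$ with $\tilde a$ costs $\nu^{3/4}\beta$. Consider
\[
\mL_{\sigma_0}\mM_0(u_1,\tilde u)-\mM_0(\mL_{\sigma_1}u_1,\tilde u)-\mM_0(u_1,\mL_{\sigma_2}\tilde u).
\]
The time derivatives cancel. In every other term, move the coefficient $V$ or $a$ so that it multiplies $\tilde u$ directly. In the term containing $\mL_{\sigma_i}$ it moves a distance $\les\nu_i^{-1}$. By \eqref{holder} this costs $\Omega_*^{-1}\nu_i^{3/4}\beta$. After the move, the terms with $V$ cancel by the Leibniz rule. The terms with $a$ add up to the localized product of $u_1$ and $a\tilde au_2$. Finally $a\tilde a-1=O_\infty(\nu^{-3/4}\beta)$, and $\Omega_*\les\nu^{3/2}$.
\end{proof}

From now on $p=2$ in both cases. In case (L) we also assume
\begin{equation}\label{betaL}
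|\dot U|_{\nu,\infty}\le\nu^{1+\delta/4}\beta\alpha_1 .
\end{equation}
With Bernstein's inequality this gives $\|\dot w_\nu\|_\infty\les\nu^{7/4+\delta/4}\ep_\nu\alpha_1$. We say that a function is \emph{negligible} if it is $O_2(\beta^2\alpha)$ plus, in case (L), a function $O_1(\la^{-1/4-\delta}\beta\alpha)$ with spectrum in $|\xi|\les\la$.

\begin{proposition}\label{prop:nf}
\textnormal{(i)} Let $\mathcal S\in\la^{3/2}\mR$, or let $\mathcal S=S\Op(\varkappa)f^\mp$ with $S$ slow. Then there is $K=O_2(\ep\alpha)$ such that $P\mathcal S-\mP_\pm K$ is negligible.

\textnormal{(ii)} If $\mT$ is residual, there is an operator $\mathcal K=O(\ep)$ with
\[
\|\la^{3/2}P\mT P-[\mP_\pm,\mathcal K]\|_{L^2\to L^2}\les\beta^2 .
\]
\end{proposition}

\begin{proof}
After multiplication by $\la^{3/2}$, the terms (R2) and (R3) are negligible. In (R1), split both waves by Corollary \ref{cor:split} and apply Lemma \ref{lem:nf}. By \eqref{slowcomm}, moving $S$ and $P$ across $\mL_\pm$ costs $\la^{3/4}\beta\cdot\ep\alpha\le\beta^2\alpha$. It remains to sum the corrections $\mM$ and the three error terms. They all carry the factor $\theta=\la^{3/2}\kappa/\Omega_*$.

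\emph{Range (a).} Here $\theta\sim\nu/\la$. The corrections sum to $\sum_\nu(\nu/\la)\ep_\nu\alpha\les\ep\alpha$. The errors are $\la^{3/4}\beta$ times this.

\emph{Range (b), case (N).} Here $\theta\sim(\nu/\la)^{1/2}$. The corrections and the errors sum to
\[
\sum_\nu(\nu/\la)^{1/2}\ep_\nu\alpha_\nu\les\ep\alpha,\qquad\sum_\nu(\nu/\la)^{1/2}\beta^2\alpha_\nu\les\beta^2\alpha .
\]

\emph{Range (b), case (L).} Here $\theta\sim(\la/\nu)^{1/2}$. As $\ep_\nu\les(\la/\nu)^{1/2}\ep$, the corrections sum to $O_2(\ep\alpha)$. In the errors put both factors in $L^2$. Their $L^1$ norms sum to
\[
\sum_\nu(\la/\nu)^{1/2}\,\nu^{3/4}\beta\,\nu^{-1-\delta}\alpha_\nu\les\la^{-1/4-\delta}\beta\alpha .
\]

\emph{Range (c).} Write $\mu=\nu'$, so that $\theta\sim\la/\mu$. Put $w_\nu$ in $L^2$ and $\dot w_\mu$ in $L^\infty$. The corrections sum to
\[
\sum_{\mu\les\la}\frac\la\mu\,\la^{-1-\delta}\mu^{7/4+\delta/4}\ep_\mu\alpha_1\les\la^{3/4-3\delta/4}\ep\alpha_1\le\ep\alpha .
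\]
Two of the errors are $\la^{3/4}\beta$ times this. In the one containing $\mL_\pm\dot w_\mu$, put $w_\nu$ in $L^\infty$ instead. This gives $\sum_\mu(\la/\mu)\,\ep\,\mu^{3/4}\beta\alpha_\mu\les\beta^2\alpha$.

Next consider $S\Op(\varkappa)f^\mp$. Up to $O_\infty(\beta^2)$, the functions $\varpi_z$ and $\zeta^\flat_z$ are sums of $\mu^{3/2}w_{\mu,\pm}$ and of $\mu w_{\mu,\pm}$ respectively. Also $\la^{-1/2}\varpi$ is slow. So, up to a negligible term, $S\Op(\varkappa)f^\mp$ is an average of sums $\sum_\mu\la^{1/2}\mu\,S(w_{\mu,\pm}S'f^\mp)$. By Remark \ref{rem:local} we may take $S'$ supported where $\varphi_1=1$. Then $\mL_\mp S'f^\mp=O_2(\la^{3/4}\beta\alpha)$. The two high frequency signs differ, so $\Omega_*\sim\la^{3/2}$ and $\theta\sim\mu/\la$, as in range (a). This proves (i).

For (ii), repeat the argument for range (a) with $u_2=S'Pu$ and $u$ arbitrary. The term $\mM(u_1,\mL_\pm u_2)$ is now kept. By \eqref{slowcomm} it supplies the second half of the commutator.
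\end{proof}

\subsection{An almost conserved frequency}
Let $k=\xi/\sg$ be the frequency with respect to arclength. For $\xi\sim\la$ put
\[
j=\sg\sV+b^\flat,\qquad\Xi_\pm=k^{3/2}\pm jk .
\]
Let $\phi$ be real and smooth on $(0,\infty)$, and constant near $0$ and near $\infty$. Put $q_\phi=\phi(\Xi_\pm/\la^{3/2})$, extended to all $\xi$ by these constants. We take $P$ equal to $1$ near the set where $q_\phi$ varies.

\begin{lemma}\label{lem:cons}
We have $[\mP_\pm,\Op(q_\phi)]=\la^{3/2}P\mT P+O(\beta^2)$ with $\mT$ residual.
\end{lemma}

\begin{proof}
We have $A_\pm=\pm\Xi_\pm-b^\flat k$ modulo $\la^{1/2}\Sigma$. The latter part has bracket $\les\la^{1/2}\ep\le1$ with $q_\phi$. By Lemma \ref{lem:coef},
\[
k_t-\{b^\flat k,k\}=-k\,(\sg_t-b^\flat_z)/\sg=O_\infty(\la\beta^2).
\]
Since $\Xi_\pm$ commutes with $q_\phi$, it follows that
\[
\d_tq_\phi+\{A_\pm,q_\phi\}=\pm\la^{-3/2}\phi'(\Xi_\pm/\la^{3/2})\,k\,\big(j_t-b^\flat j_z/\sg\big),
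\]
up to symbols in $\Sigma$ multiplied by functions $O_\infty(\beta^2)$. The last factor is a combination of $\varpi_t$, $\varpi\varpi'_z$, $\varpi\varpi'\zeta^\flat_z$ whose coefficients are smooth functions of $\zeta^\flat$. By \eqref{osc}, the right side quantizes to $\la^{3/2}$ times a residual operator. Conclude by Lemma \ref{lem:weyl} and Remark \ref{rem:local}.
\end{proof}

Choose a real $\varphi\in C_c^\infty(0,\infty)$ such that $q_\varphi=1$ for $\la/4\le\xi\le4\la$. By Proposition \ref{prop:sym}, Lemma \ref{lem:cons} and Proposition \ref{prop:nf}(i), there are functions
\begin{equation}\label{Zeq}
Z^\pm=\Op(q_\varphi)f^\pm+O_2(\ep\alpha)\qquad\text{such that $\mP_\pm Z^\pm$ is negligible.}
\end{equation}
Let $P_\la^+$ be the positive half of the dyadic projection. Inverting the symmetrizer up to $O(\ep)$, and using Bernstein's inequality on the error, we get
\begin{equation}\label{coerc}
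|\dot U|_{\la,2}\les\sum_\pm\|Z^\pm\|_2+\la^{-1/2}\alpha,\qquad|\dot U|_{\la,\infty}\les\sum_\pm\|P_\la^+Z^\pm\|_\infty+\alpha .
\end{equation}

\section{A priori estimates}\label{sec:apriori}

The main result of this section is Theorem \ref{thm:apriori}. Until then we assume that the envelope is independent of time and that
\[
\mathcal B:=\int_0^T\beta^2\,dt\le1 .
\]

\subsection{Strichartz estimate}

\begin{lemma}\label{lem:str}
$\|P_\la^+Z^\pm\|_{L^2(0,T;L^\infty)}\les\la^{1/4}(\log\la)^{1/2}\alpha$.
\end{lemma}

\begin{proof}
We treat the sign $+$ and omit it. For the other sign, replace $nt$ by $-nt$ below. By \eqref{Zeq} and Bernstein's inequality,
\[
\|Z\|_2\les\alpha,\qquad\|\mP Z\|_2\les\la^{1/2}\beta^2\alpha .
\]
Divide $[0,T]$ into at most $\la^{1/2}+1$ intervals $I$ with $\int_I\beta^2\le\la^{-1/2}$. Then $|I|\le\la^{-1/2}$. It suffices to prove
\begin{equation}\label{strI}
\|P_\la^+Z\|_{L^2(I;L^\infty)}^2\les\alpha^2\log\la .
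\end{equation}

\emph{Step 1: The velocity operator.} Choose $\phi$ nondecreasing and equal to $\frac32x^{1/3}$ on a neighbourhood of a compact interval $J$ whose interior contains the support of $\varphi$. Put $v_0=\la^{1/2}\phi((k/\la)^{3/2})$. Since $j$ is bounded, Lemma \ref{lem:cons} and Proposition \ref{prop:nf}(ii) give an operator $\bv=\la^{1/2}(\Op(q_\phi)-\mathcal K)$ with
\begin{equation}\label{vel}
\bv=\Op(v_0)+O(1),\qquad\|[\mP,\bv]\|_{L^2\to L^2}\les\la^{1/2}\beta^2 .
\end{equation}
The map $[\mP,\cdot]$ commutes with taking adjoints, so we may take $\bv$ self-adjoint.

Let $X(t,z)=\int_0^z\sg\,dz'$. An integration by parts gives $|X_t|\les\|\eta_t\|_\infty+\|\zeta_z\|_2\|\eta_t\|_2\les1$. Expanding $X(z)-X(z')$ at the midpoint in the kernel of $[\Op(A),X]$, we find
\[
[\mP,X]=\Op\big(\sg\,\d_\xi(\varphi_1k^{3/2})\big)+O(1).
\]
Let $\mathcal J$ be the set of integers in $\la^{1/2}\phi(J)$. For $n\in\mathcal J$, the symbol $v_0-n$ has only one zero, at $k=k_n=(2n/3)^2$, and it is simple. Both $\sg\d_\xi(\varphi_1k^{3/2})-n$ and $\xi-k_n\sg$ vanish there. Dividing these symbols by $v_0-n$ and using $\la^{1/2}\ep\le1$, we obtain, uniformly in $n$,
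\begin{gather}
\|[\mP,X-nt]u\|_2\les\|(\bv-n)u\|_2+\|u\|_2,\label{div1}\\
\la^{-1/2}(D-k_n\sg)P_\la^+=O(1)\,(\bv-n)+O(1).\label{div2}
\end{gather}

\emph{Step 2: Decomposition in velocity.} Take $\chi_0\in C_c^\infty(\R)$ with $\sum_{n\in\mathbb Z}\chi_0(\cdot-n)=1$, and put
\[
Z_n=\chi_0(\bv-n)Z,\qquad Z'_n=(\bv-n)Z_n .
\]
We have $\|[\mP,e^{i\tau\bv}]\|\le|\tau|\,\|[\mP,\bv]\|$. Write $\chi_0(\bv-n)=\frac1{2\pi}\int\hat\chi_0(\tau)e^{-in\tau}e^{i\tau\bv}d\tau$ and apply Bessel's inequality on each $\tau$-interval of length $2\pi$. With the spectral theorem, this gives
\begin{equation}\label{win}
\sum_n\|Z_n\|_2^2\les\alpha^2,\qquad\Big(\sum_n\|\mP Z_n\|_2^2\Big)^{1/2}\les\la^{1/2}\beta^2\alpha .
\end{equation}
The same holds for $Z'_n$.

The indices outside $\mathcal J$ are harmless. By Duhamel's formula, $e^{i\tau\bv/\la^{1/2}}-\Op(e^{i\tau q_\phi})$ has norm $\les\langle\tau\rangle^C\la^{-1/2}$. Take $\tilde\chi$ smooth, supported in the interior of $\phi(J)$, and equal to $1$ near $\phi(\operatorname{supp}\varphi)$. By \eqref{Zeq}, $Z=\tilde\chi(\bv/\la^{1/2})Z+O_2(\la^{-1/2}\alpha)$. Hence
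\[
P^+_\la Z=\sum_{n\in\mathcal J}P_\la^+Z_n+O_\infty(\alpha).
\]

\emph{Step 3: Decomposition in space.} For $n\in\mathcal J$ and $l\in\mathbb Z$ put
\[
x_{nl}=\la^{1/2}(X-nt)-l,\qquad\chi_{nl}=\chi_0(x_{nl}).
\]
By Taylor's formula, $[\mP,\chi_{nl}]=\la^{1/2}\chi_0'(x_{nl})[\mP,X-nt]$ plus a remainder. The kernel of the remainder is bounded, in $\ell^2_l$, by $C\la|z-z'|^2$ times the absolute value of the kernel of $\Op(A)$. So it is $O(\la^{1/2})$. By \eqref{div1} and \eqref{win},
\[
\Big(\sum_{n,l}\|\mP(\chi_{nl}Z_n)\|_2^2\Big)^{1/2}\les\la^{1/2}\beta^2\alpha,
\]
and likewise for $Z_n'$. Since $\Op(A)$ is self-adjoint, $\frac d{dt}\|u\|_2\le\|\mP u\|_2$. Minkowski's inequality now gives
\[
\sum_{n,l}m_{nl}^2\les\alpha^2,\qquad m_{nl}:=\sup_{t\in I}\big(\|\chi_{nl}Z_n\|_2+\|\chi_{nl}Z_n'\|_2\big).
\]

\emph{Step 4: Overlap of the packets.} On the interval $I_z$ of length $\la^{-1/2}$ centred at $z$, Sobolev's inequality for $e^{-ik_nX}u$ reads
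\[
|u(z)|\les\la^{1/4}\|u\|_{L^2(I_z)}+\la^{-1/4}\|(D-k_n\sg)u\|_{L^2(I_z)}.
\]
By \eqref{div2} and the decay of the kernels,
\[
|P^+_\la Z_n(t,z)|\les\la^{1/4}\sum_l\langle x_{nl}(t,z)\rangle^{-2}m_{nl}.
\]
Let $z(t)$ be any measurable function. Define $\mathcal U:\ell^2\to L^2(I)$ by $\mathcal Um=\sum_{n,l}\langle x_{nl}(t,z(t))\rangle^{-2}m_{nl}$. With $x(t)=X(t,z(t))$, the kernel of $\mathcal U\mathcal U^*$ is bounded by a constant times
\[
\sum_{n\in\mathcal J}\big\langle\la^{1/2}\big(x(t)-x(t')-n(t-t')\big)\big\rangle^{-2}\les\min\Big\{\la^{1/2},\frac1{\la^{1/2}|t-t'|}\Big\}.
\]
By Schur's test, $\|\mathcal U\|^2\les\la^{-1/2}\log\la$. This proves \eqref{strI}.
\end{proof}

\subsection{Uniform a priori estimates}

\begin{lemma}
For all $\la\ge1$,
\begin{gather}
\sup_{0\le t\le T}|\dot U|_{\la,2}\les\sum_{\nu\sim\la}|\dot U(0)|_{\nu,2}+\mathcal B^{1/4}\alpha_\la,\label{en}\\
\big\||\dot U|_{\la,\infty}\big\|_{L^2(0,T)}\les T^{\delta/8}\la^{1/4+\delta/8}\alpha_\la .\label{st}
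\end{gather}
\end{lemma}

\begin{proof}
Let $\la\ge\la_0$. We claim that $|\langle\mP_\pm Z^\pm,Z^\pm\rangle|\les\beta^2\alpha^2$. Only the $L^1$ part $e$ of $\mP_\pm Z^\pm$, in case (L), needs comment. By \eqref{Zeq}, \eqref{betaL} and Bernstein's inequality,
\[
|\langle e,Z^\pm\rangle|\les\la^{-1/4-\delta}\beta\alpha\,\big(\la^{1+\delta/4}\beta\alpha_1+\la^{1/2}\ep\alpha\big)\les\beta^2\alpha^2 .
\]
Hence $\|Z^\pm(t)\|_2\les\|Z^\pm(0)\|_2+\mathcal B^{1/2}\alpha$. With \eqref{coerc}, this gives \eqref{en} when $\la\ge\max\{\la_0,\mathcal B^{-1/2}\}$. For smaller $\la$, integrate \eqref{Ut} and use $\la^{3/2}\mathcal B\les\mathcal B^{1/4}$.

By Lemma \ref{lem:str} and \eqref{coerc}, the left side of \eqref{st} is $\les\la^{1/4}(\log2\la)^{1/2}\alpha_\la$. By Bernstein's inequality it is also $\les T^{1/2}\la^{1/2}\alpha_\la$. Interpolate, with weight $\delta/4$ on the second bound.
\end{proof}

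For $\sigma\in\R$ and $\dot U_0\in\X^\sigma$ put
\begin{equation}\label{env}
c_\nu=\nu^{-\delta/4}+\sum_\mu\min\{\mu/\nu,\nu/\mu\}^{\delta/4}\,\mu^{\sigma-1/2}|\dot U_0|_{\mu,2}.
\end{equation}
The map $\dot U_0\mapsto(c_\nu)$ is continuous from $\X^\sigma$ to $\ell^2$, and $\|c_\nu\|_{\ell^2}\les1+\|\dot U_0\|_{\X^\sigma}$.

\begin{theorem}\label{thm:apriori}
Let $U\in C([0,T];\X^{10})$, $T\le1$, be a solution satisfying \eqref{M}. If $U(0)\in\X^\sigma$ with $\sigma\ge s_0$, and $c_\nu$ is formed from $U(0)$, then
\begin{equation}\label{apN}
\sup_{0\le t\le T}|U(t)|_{\nu,2}\le C(R,M,\delta,\sigma)\,\nu^{1/2-\sigma}c_\nu .
\end{equation}
Every solution $\dot U\in C([0,T];\X^8)$ of the linearized system satisfies
\begin{equation}\label{apL}
\sup_{0\le t\le T}\|\dot U(t)\|_{\X^{-1/4}}\le C(R,M,\delta)\|\dot U(0)\|_{\X^{-1/4}}.
\end{equation}
\end{theorem}

\begin{proof}
In case (L) take $\sigma=-\frac14$. By linearity it suffices to bound $\dot U$ by a constant when $\|\dot U(0)\|_{\X^{-1/4}}\le1$. In both cases put $\alpha_\nu=\nu^{1/2-\sigma}c_\nu$. We show that the bound $|\dot U|_{\nu,2}\les\alpha_\nu$ persists for a time depending only on $R,M,\delta,\sigma$. The theorem then follows by iteration, so we assume that $T$ is small.

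Let $\beta_0=1+\sum_\nu\nu^{3/4+\delta}|U|_{\nu,\infty}$. By \eqref{M}, $\nu^{-1-2\delta}$ is an envelope of type (N). On any interval $[0,T']$ where $\int\beta_0^2\le1$, \eqref{st} gives $\|\beta_0\|_{L^2}\les T^{\delta/8}$. By continuity in $T'$, this bound holds on $[0,T]$.

Let $\mA=1+\sup_{t,\nu}|\dot U|_{\nu,2}/\alpha_\nu$. In case (N) we make it finite by adding $\tau\nu^{-2}$ to $\alpha_\nu$, and let $\tau\to0$ at the end. Then $\mA\alpha_\nu$ is an envelope on $[0,T]$. In case (N) take $\beta=\beta_0$. In case (L) take
\[
\beta=\beta_0+(\mA\alpha_1)^{-1}\sum_\nu\nu^{-1-\delta/4}|\dot U|_{\nu,\infty},
\]
so that \eqref{betaL} holds for this envelope. Here $\alpha_\nu\les\nu^{3/4}\alpha_1$, so \eqref{st} and the same continuity argument give $\|\beta\|_{L^2}\les T^{\delta/8}$. In both cases \eqref{en} yields $\mA\le C+CT^{\delta/16}\mA$. Hence $\mA\le2C$ for small $T$.
\end{proof}

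\section{Cauchy problem}\label{sec:cauchy}

Fix $s>\frac32$ and choose $\delta$ with $s_0<s$. Let $\mathcal D(C_0)$ be the convex set of data satisfying \ref{A1}--\ref{A2}. Convolution with a nonnegative mollifier preserves it.

Write \eqref{zak} as $U_t=\mathfrak F(U)$. Defined variationally, $G[\eta]\psi\in H^{-1/2}$ depends continuously on $(\eta,\psi)\in W^{1,\infty}\times H^{1/2}$ where $\inf\eta>0$. By \eqref{holder} and density, it is bounded in $H^{(1+\delta)/2}$ on the sets \eqref{M}. By interpolation, it is continuous from $\X^{s_0}$ to $H^{1/2+\delta/4}$. Therefore
\begin{equation}\label{F}
\mathfrak F:\X^{s_0}\to\X^0\quad\text{is continuous and bounded on the sets \eqref{M}.}
\end{equation}

\subsection{Existence and stability}

\begin{proof}[Proof of Theorems \ref{thm:exist} and \ref{thm:uniq}(ii)]
\emph{Step 1: Smooth data.} Let $U_0\in\mathcal D(C_0)\cap H^\infty$ and $M=2C_0$. Theorem \ref{thm:reg} gives a maximal solution in $\X^{10}$. As long as $t\le1$ and \eqref{M} holds, \eqref{apN} bounds all its Sobolev norms. In particular $\|U\|_{\X^s}\le C(s,R,C_0)$. By \eqref{F} and interpolation,
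\[
\|U(t)-U_0\|_{\X^{s_0}}\le Ct^{1-s_0/s}.
\]
So \eqref{M} cannot fail before a time $T=T(s,R,C_0)$, and the solution is smooth on $[0,T]$.

\emph{Step 2: Differences.} Join two such data by a segment $U_0^\tau$, $0\le\tau\le1$. By Step 1 and Theorem \ref{thm:reg}, the map $\tau\mapsto U^\tau$ is Lipschitz into $C([0,T];\X^\sigma)$ for every $\sigma$. By the equation, it is also Lipschitz into the Hilbert spaces $H^1(0,T;\X^\sigma)$. It is therefore differentiable almost everywhere and is the integral of its derivative, which solves the linearized system. Integrating \eqref{apL} in $\tau$ gives \eqref{lip} for smooth data.

\emph{Step 3: Rough data.} Let $U_0\in\mathcal D(C_0)$, and let $U^n$ be the solutions with mollified data. By \eqref{lip}, each dyadic piece of $U^n$ converges uniformly in time. The sequences \eqref{env} of the mollified data are bounded by that of $U_0$. By \eqref{apN}, the high frequency tails of $U^n(t)$ are thus small in $\X^s$, uniformly in $n$ and $t$. Hence $U^n$ converges in $C([0,T];\X^s)$. It converges in $C([0,T];\X^\sigma)$ if $U_0\in\X^\sigma$. The limit solves \eqref{zak} by \eqref{F}, and it inherits \eqref{apN} and \eqref{lip}.

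If a sequence in $\mathcal D(C_0)$ converges in $\X^s$, the sequences \eqref{env} converge in $\ell^2$. The same argument then shows that the solutions converge in $C([0,T];\X^s)$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:uniq}(i)]
Let $U$ be such a solution. By \eqref{F} it is Lipschitz in time with values in $\X^0$. So $U(t)\in\mathcal D(C_1)$ for all $t$ and some $C_1$, and $U$ is continuous in $\X^{s_0}$ by interpolation. By \eqref{F} again, $U\in C^1([0,T'];\X^0)$.

Let $\mathsf S_t$ be the flow constructed above. For a short time it maps $\mathcal D(C_1)$ into some $\mathcal D(C_2)$. Let $\tau\le T'$ be smaller than the existence times for both sets. The identity $\mathsf S_{t+t'}=\mathsf S_t\mathsf S_{t'}$ holds on $\mathcal D(C_1)$ for $t+t'\le\tau$, since it holds for smooth data and the flow is continuous. Put
\[
\Phi(t)=\mathsf S_{\tau-t}U(t),\qquad0\le t\le\tau .
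\]
By \eqref{lip},
\[
\|\Phi(t+\theta)-\Phi(t)\|_{\X^{-1/4}}\le C\|U(t+\theta)-\mathsf S_\theta U(t)\|_{\X^0}.
\]
The two curves on the right are of class $C^1$ in $\X^0$, with bounded derivatives. At $\theta=0$ they have the same value and the same derivative $\mathfrak F(U(t))$. So $\Phi$ is Lipschitz and its right derivative vanishes everywhere. Hence $\Phi$ is constant, that is, $U(\tau)=\mathsf S_\tau U(0)$. Finitely many such steps cover $[0,T']$.
\end{proof}

\appendix

\section{Paradifferential calculus}\label{app}

\begin{lemma}\label{lem:prod}
Let $m$ be a function with $\|m_\nu\|_\infty\les\nu^{k-\delta}\ep_\nu$ and $\|m_\nu\|_2\les\nu^{k-1-\delta}$. Let $\|f_\nu\|_p\les\nu^l\alpha_\nu$ for an envelope of type (L). If $k+l\le0$ and $l\ne-\frac34$ is a half-integer or an integer, then
\[
\sum_{\nu\gtrsim\la}\sum_{\nu'}\|P(m_\nu f_{\nu'})\|_p\les\la^{k+\max\{l,-3/4\}}\ep\alpha .
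\]
If $k=l=0$ and the bounds for $m_\nu$ or for $f_\nu$ have an extra factor $\ep_\nu$, the right side gains a factor $\ep$. One of the two functions may be measured in $L^2_y$ as well. For $\la\sim1$, $P$ may be a low frequency projection.
\end{lemma}

\begin{proof}
The terms with $\nu\sim\la\gtrsim\nu'$ are bounded by $\la^{k-\delta}\ep\,\nu'^{\,l}(\nu'/\la)^{3/4-\delta/4}\alpha$. For $\nu\sim\nu'\gg\la$, the inequalities of H\"older and Bernstein give the bound
\[
\min\{\|m_\nu\|_\infty,\la^{1/2}\|m_\nu\|_2\}\,\|f_{\nu'}\|_p\les\nu^{k+l-\delta}(\la/\nu)^{3/4}\ep\,\alpha_\nu .
\]
Both series sum as claimed. For the second claim, use $\ep_\nu\les\ep$ for $\nu\gtrsim\la$, and $\ep_{\nu'}\alpha_{\nu'}\les(\la/\nu')^{\delta/4}\ep\alpha$ for $\nu'\les\la$.
\end{proof}

\begin{lemma}\label{lem:taylor}
Let $\Gamma$ be smooth, and let $u$ be a bounded real vector function with $\|u_\nu\|_\infty\les(1+\nu/\la)^{1/2}\nu^{-\delta}\ep_\nu$. Then
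\begin{equation}\label{trunc}
\Gamma(u)^\flat=\Gamma(u^\flat)+O_\infty(\ep^2).
\end{equation}
Suppose also that, after subtracting a constant, $\|u_\nu\|_p\les(1+\nu/\la)^{1/2}\alpha_\nu$ for a sequence with the properties in (N). Then
\begin{equation}\label{taylor}
P\Gamma(u)=P\big\{\Gamma'(u^\flat)P'u+\tfrac12\Gamma''(u^\flat)P'(u^\sharp\otimes u^\sharp)\big\}+O_p(\ep^2\alpha).
\end{equation}
If $m$ has order $0$, then
\begin{equation}\label{comm}
\|(mf)^\flat-m^\flat f^\flat\|_\infty\les\ep\|f_{\le\la}\|_\infty+\sum_{\nu>\la}\nu^{-\delta}\ep_\nu\|f_\nu\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
We have $u^\sharp=O_\infty(\ep)$ and $\la^{-k}\d_z^ku^\flat=O_\infty(\ep)$ for $k\ge1$. Hence $|u(z-y)-u^\flat(z)|\les\ep\langle\la y\rangle$. Write $\Gamma(u)^\flat(z)$ as a convolution and expand $\Gamma$ at $u^\flat(z)$. The linear term integrates to zero, which proves \eqref{trunc}. The same pointwise bound proves \eqref{comm} for $f_{\le\la}$. The higher pieces of $f$ contribute only through high-high products.

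For \eqref{taylor}, expand $\Gamma(u^\flat+u^\sharp)$ to second order. Since $u^\sharp=O_p(\alpha)$, the remainder is $O_p(\ep^2\alpha)$, and \eqref{trunc} allows us to insert $P'$. It remains to show that $P\Gamma(u^\flat)=O_p(\ep^2\alpha)$. It suffices to bound $P\la^{-n}\d_z^n\Gamma(u^\flat)$ for one large $n$. This is a sum of terms
\[
P\Big(\Gamma^{(l)}(u^\flat)\prod_{i=1}^l\la^{-k_i}\d_z^{k_i}u^\flat\Big),\qquad k_i\ge1,\quad\sum k_i=n .
\]
A factor with $k_i>N$ is $O_p(\alpha)$. If there is such a factor and $l\ge3$, we are done. If $l\le2$, there is such a factor and the product has spectrum in $|\xi|\ll\la$. Then \eqref{trunc} for $\Gamma^{(l)}$ supplies the factor $\ep^2$. If all $k_i\le N$, then $l\ge n/N$ and the term is $O_p(\ep^{l-1}\alpha_1)$. This is $O_p(\ep^2\alpha)$ for large $n$, since $\ep\le\la^{-1/2}$ and $\alpha_1\le\la^N\alpha$.
\end{proof}

\begin{remark}\label{rem:local}
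By \eqref{trunc}, up to an operator $O(\ep^2)$, a symbol $\Gamma(\bu,\xi/\la)$ shifts frequencies by at most $2\la/\Lambda$ and acts only on frequencies near its support. So a relation valid after a cutoff $P$ may be composed with such an operator. The cost is a slightly smaller cutoff and a relative error $\ep^2$. Cutoffs may be inserted at the same cost.
\end{remark}

\begin{lemma}\label{lem:weyl}
For $q_1,q_2\in\Sigma$, the operator
\[
\Op(q_1)\Op(q_2)-\Op\big(q_1q_2+\tfrac1{2i}\{q_1,q_2\}\big)
\]
is residual. If one of the symbols is instead $\la^{-1}\bu_z$ times a symbol in $\Sigma$, then $\Op(q_1)\Op(q_2)-\Op(q_1q_2)$ is residual. If $e$ has the form \eqref{osc} and $q\in\Sigma$, then $\Op(\la^{-2}eq)$ is residual.
\end{lemma}

\begin{proof}
Let $\check q(z,y)$ be the inverse Fourier transform of $q$ in $\xi$. It is a smooth function of $\bu(z)$ and decays rapidly for $|y|\gg\la^{-1}$. We have
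\[
\Op(q)f(z)=\int\check q(z-\tfrac y2,y)f(z-y)\,dy .
\]
Translations by $y$, and translates of smooth functions of $\bu$, are slow with bounds polynomial in $\la y$. This proves the last claim, once cutoffs are inserted on both sides by Remark \ref{rem:local}. With $\bar z=z-(y_1+y_2)/2$,
\[
\Op(q_1)\Op(q_2)f(z)=\iint\check q_1(\bar z+\tfrac\theta2y_2,y_1)\,\check q_2(\bar z-\tfrac\theta2y_1,y_2)\,f(z-y_1-y_2)\,dy_1dy_2\,\Big|_{\theta=1}.
\]
Expand in $\theta$ at $0$. The terms of order zero and one give the product and the bracket. The integral remainder contains either two factors $\la^{-1}\bu_z$, and is then $O(\ep^2)$, or one factor $\la^{-2}\bu_{zz}$. In the second case it is residual by Lemma \ref{lem:coef} and the argument just given. For the second claim, stop the expansion one order earlier.
\end{proof}

\end{document}
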